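\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[british]{babel}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ind}[1]{\mathbf{1}(#1)}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\scalar}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Superconcentration at the Tracy--Widom Scale\\ for Sums of Independent Random Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider sums $X$ of independent, centred, bounded $n\times m$ random matrices. The entries of $X$ may be dependent, and no symmetry of the laws is assumed. Let $\sigma_1^2\leq\sigma_2^2$ be the norms of $\E X^*X$ and $\E XX^*$, and let $v^2$ bound the Gram matrix of the summands. We prove that the norm of $X$ exceeds $\sigma_1+\sigma_2$, corrected by an explicit third-moment term, by $t\,v^{4/3}\sigma_1^{-1/3}$ with probability at most $Cn\,\ee^{-ct^{3/2}}$. A refinement of the prefactor establishes the small-deviation inequality conjectured by Brailovskaya and van Handel for matrices with independent bounded entries. If $\E X^*X$ and $\E XX^*$ are multiples of the identity, we also control the lower tail, so that the fluctuations of the norm are bounded on the Tracy--Widom scale from both sides. The same method bounds the smallest singular value from below.
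\end{abstract}

\section{Introduction}

Brailovskaya and van Handel \cite{BvH} recently showed that the norm of an inhomogeneous Gaussian matrix obeys a tail bound on the Tracy--Widom scale. Let $X$ be an $n\times m$ matrix with independent centred entries, and suppose that
\begin{equation}\label{entry parameters}
\sigma_1^2:=\max_b\sum_a\E\abs{X_{ab}}^2\;\leq\;\sigma_2^2:=\max_a\sum_b\E\abs{X_{ab}}^2\,.
\end{equation}
For Gaussian entries with standard deviation at most $\sigma_*$, their Theorem 1.4 reads
\begin{equation}\label{BvH bound}
\P\Bigl(\norm X>\sigma_1+\sigma_2+t\,\sigma_*^{4/3}\sigma_1^{-1/3}\Bigr)\;\leq\;C\,\frac{n\sigma_*^2}{\sigma_1^2}\,\ee^{-ct^{3/2}}
\end{equation}
for deviations up to $\sigma_2$. Block-diagonal matrices show that this is essentially optimal. Concentration of measure only detects the much larger scale $\sigma_*$, so \eqref{BvH bound} is an instance of \emph{superconcentration} \cite{Cha}. The proof rests on Wick's formula. It covers symmetric entries whose moments are dominated by Gaussian ones, but not, for example, the centred adjacency matrix of a sparse random graph. It is conjectured in \cite[Section 1.2.3]{BvH} that \eqref{BvH bound} holds for arbitrary bounded centred entries, with $\sigma_*:=\max_{a,b}\norm{X_{ab}}_\infty$.

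In this paper we prove this conjecture, as a special case of a matrix concentration inequality for sums $X=\sum_iZ_i$ of independent random matrices with \emph{dependent} entries. We also address the other half of superconcentration, on which \eqref{BvH bound} is silent. Under a natural isotropy condition we prove that $\norm X$ does not fall below $\sigma_1+\sigma_2$ by more than the Tracy--Widom scale, up to a third-moment correction. This bounds the variance of the norm.

Our starting point is an idea that Erd\H os and Knowles \cite{EK} developed, following Feldheim and Sodin \cite{FS,Sod}, to prove quantum diffusion for band matrices. Nonbacktracking powers of a random matrix satisfy the Chebyshev recursion up to errors. The errors come from the fluctuations of $\abs{X_{ab}}^2$ and from the cubes $\abs{X_{ab}}^2X_{ab}$, and they can be controlled for paths of polynomial length. In \cite{EK} the nonbacktracking path is called the \emph{stem}, and the errors grow on it as \emph{boughs}. Their Theorem 3.4 deduces an upper bound on the largest eigenvalue of a Hermitian matrix with independent, symmetrically distributed entries, which is a precursor of \eqref{BvH bound}.

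Two obstacles arise in our setting. First, when the entries are dependent there are no lattice paths to count. We therefore regard the extension of a nonbacktracking word by one step as an operator on $L^2$ of the probability space, which is nearly an isometry. Second, without symmetry a summand may be used an odd number of times. The resulting boughs have size $\sigma_*$, well above the scale to be resolved. We show that, up to an explicit deterministic term, they act only at second order on vectors near the spectral edge. For the lower tail we show that the stem almost commutes with functions of $\norm X$. Hence a stem can be grown on any event described by a function of low degree, and it produces a singular value near the edge on that event.

The operator formalism is not ours. Bandeira, Kunisky, Nizi\'c-Nikolac, Pesenti and Wang \cite{BKNPW} split a Gaussian matrix into creation and annihilation parts, and bound these on polynomials of low degree by a partial transposition. Lemmas \ref{lem:crossing} and \ref{lem:contraction} below adapt their argument to the Hoeffding decomposition. They obtain Khintchine inequalities, and announce Bernstein-type inequalities by operator methods. The error terms in \cite{BKNPW}, and in the other general results for dependent entries \cite{BBvH,BCSvH,BvH2,Tro}, are at least of the size given by concentration of measure. The same holds for the bounds for independent entries in \cite{BavH,LvHY,BBK}; see also \cite{DZ} for the smallest singular value. Tail bounds on the Tracy--Widom scale are known for homogeneous models, such as the classical ensembles \cite{LR} and Wigner matrices \cite{EX}. To our knowledge, the results for general dependent entries, and the lower tail for an arbitrary doubly stochastic variance profile, are new even in the Gaussian case.

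Section \ref{sec:setup} defines the model and Section \ref{sec:results} states the results. In Section \ref{sec:calculus} we set up the operator calculus, and in Section \ref{sec:reduction} we reduce to isotropic matrices. Sections \ref{sec:stem} and \ref{sec:boughs} analyse the stem and the boughs; their outcome is Proposition \ref{prop:key}, on which everything else rests. Deviations outside the limiting spectrum are treated in Section \ref{sec:outer}, and the lower tail of the norm in Section \ref{sec:lower}. Section \ref{sec:entries} specializes to independent entries.

We remark that all our bounds hold up to universal constants. We do not extend the exact moment comparison of \cite{BvH}, nor the optimal constants of their large-deviation bound. Our lower tail has the Tracy--Widom scale, but not the Tracy--Widom decay $\ee^{-ct^3}$.

\subsubsection*{Conventions}
The letters $C$ and $c$ stand for large and small positive constants, which may change from line to line. They are universal, except in statements on the smallest singular value, where they may depend on the parameter $\kappa$. We write $\abs\cdot$ for the Euclidean norm, $\norm\cdot$ for operator and $L^2$ norms, and $\norm\cdot_\HS$ for the Hilbert--Schmidt norm. Appendix \ref{app:list} lists the main symbols.

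\section{The setup}\label{sec:setup}

Let $Z_1,\dots,Z_p$ be independent, bounded, complex $n\times m$ random matrices with $\E Z_i=0$, and set
\[
X:=\sum_iZ_i\,.
\]
Let $v$ be a number such that
\begin{equation}\label{def v}
\Bigl\lVert\sum_ic_iz_i\Bigr\rVert_\HS\leq v\,\abs c
\qquad\text{for all $c\in\C^p$ and all $z_i$ in the support of $Z_i$.}
\end{equation}
By duality, this means $\sum_i\abs{\tr M^*z_i}^2\leq v^2\norm M_\HS^2$ for all $M$. Thus $v$ is an almost sure version of the covariance parameter of \cite{BBvH}. For all matrices $M$ and vectors $y$ it follows that
\begin{equation}\label{v consequences}
\norm{z_i}\leq\norm{z_i}_\HS\leq v\,,\qquad
\sum_i\abs{Mz_iy}^2\leq v^2\norm M_\HS^2\abs y^2\,.
\end{equation}
These bounds are invariant under taking adjoints, transposes and complex conjugates. We also set $R:=\max_i\operatorname{ess\,sup}\norm{Z_i}\leq v$.

Let $0<\sigma_1\leq\sigma_2$ satisfy
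\begin{equation}\label{def sigma}
\E X^*X\leq\sigma_1^2\,,\qquad \E XX^*\leq\sigma_2^2\,,\qquad \sigma_1^2\leq nv^2\,.
\end{equation}
The last condition follows from \eqref{v consequences} if $\sigma_1^2=\norm{\E X^*X}$, and $\sigma_1\leq\sigma_2$ can be arranged by passing to $X^*$. Self-adjoint matrices are included, with $\sigma_1=\sigma_2$. We call $X$ \emph{isotropic} if the first two relations in \eqref{def sigma} are equalities.

Third moments enter through
\begin{equation}\label{def gamma}
\Theta:=\E[X^*XX^*]=\sum_i\E[Z_i^*Z_iZ_i^*]\,,\qquad
\gamma:=\frac{\norm{\E[X\Theta X]}}{\sigma_1^2\sigma_2^2}\,.
\end{equation}
By Cauchy--Schwarz, $\norm\Theta\leq v\sigma_1\sigma_2$ and $\gamma\leq v$. If the summands have symmetric laws then $\gamma=0$. Finally, we define the Tracy--Widom scale, a prefactor and a rate function:
\begin{equation*}
\delta:=\frac{v^{4/3}}{\sigma_1^{1/3}}\,,\qquad
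\omega:=\min\Bigl\{1,\frac{v^2}{\sigma_1^2}+\Bigl(\frac\gamma{\sigma_1}\Bigr)^{3/2}\Bigr\}\,,\qquad
F(s):=\frac{\max\{\sigma_1^{1/2}s^{3/2},s^2\}}{v^2}\,.
\end{equation*}
Note that $F(t\delta)\geq t^{3/2}$ and $n\omega\geq1$.

\section{Results}\label{sec:results}

Our first result needs no assumption beyond those of Section \ref{sec:setup}.

\begin{theorem}\label{thm:upper}
For all $s\geq0$ we have
\[
\P\bigl(\norm X\geq\sigma_1+\sigma_2+\gamma+s\bigr)\;\leq\;Cn\omega\,\ee^{-cF(s)}\,.
\]
\end{theorem}

For the opposite bound some assumption is needed. Without one, $\norm X$ need not be close to $\sigma_1+\sigma_2$, and it may fluctuate on the scale $v$; see \cite[Section 1.2.1]{BvH}.

\begin{theorem}\label{thm:lower}
If $X$ is isotropic then, for all $t>0$,
\[
\P\bigl(\norm X\leq\sigma_1+\sigma_2-C\gamma-t\delta\bigr)\;\leq\;\frac C{t^3}\,\exp\bigl(-c\min\{t^{3/2},t\delta/R\}\bigr)\,.
\]
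\end{theorem}

Integrating the two tail bounds gives, for every isotropic $X$,
\begin{equation}\label{variance}
\E\bigl(\norm X-\sigma_1-\sigma_2\bigr)^2\;\leq\;C\gamma^2+C\delta^2\log^{4/3}(2n\omega)\,.
\end{equation}
Next, let $s_{\min}(X)$ denote the smallest eigenvalue of $(XX^*)^{1/2}$.

\begin{theorem}\label{thm:smin}
Suppose that $\E XX^*=\sigma_2^2$ and $\sigma_1\leq(1-\kappa)\sigma_2$ for some $\kappa>0$. Then for all $s\geq0$
\[
\P\bigl(s_{\min}(X)\leq\sigma_2-\sigma_1-C\gamma-s\bigr)\;\leq\;Cn\omega\,\ee^{-cF(s)}\,.
\]
\end{theorem}

For independent entries the correction $\gamma$ is negligible. Part (i) of the following corollary is the conjectured form of \eqref{BvH bound}.

\begin{corollary}\label{cor:entries}
Let $X$ have independent centred entries, or be Hermitian with independent centred entries on and above the diagonal. Suppose that $\abs{X_{ab}}\leq\sigma_*$, define $\sigma_1\leq\sigma_2$ by \eqref{entry parameters}, and put $\delta_*:=\sigma_*^{4/3}\sigma_1^{-1/3}$. Then the following hold for all $t>0$.
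\begin{enumerate}
\item[(i)] $\P\bigl(\norm X\geq\sigma_1+\sigma_2+t\delta_*\bigr)\leq Cn\sigma_*^2\sigma_1^{-2}\,\ee^{-ct^{3/2}}$.
\item[(ii)] If the variances have constant row sums and constant column sums, then $\P\bigl(\norm X\leq\sigma_1+\sigma_2-t\delta_*\bigr)\leq Ct^{-3}$.
\item[(iii)] If $\sigma_0^2:=\min_a\sum_b\E\abs{X_{ab}}^2$ satisfies $\sigma_1\leq(1-\kappa)\sigma_0$, then
\[
\P\bigl(s_{\min}(X)\leq\sigma_0-\sigma_1-t\delta_*\bigr)\leq Cn\sigma_*^2\sigma_1^{-2}\,\ee^{-ct^{3/2}}\,.
\]
\end{enumerate}
\end{corollary}

\begin{remark}
Any centred Gaussian matrix $\sum_ig_iM_i$ is the limit in law, as $q\to\infty$, of $q^{-1/2}\sum_i\sum_{l\leq q}\epsilon_{il}M_i$ with independent signs $\epsilon_{il}$. Hence Theorems \ref{thm:upper}--\ref{thm:smin} hold for Gaussian matrices with arbitrary correlations. Here $\gamma=R=0$, and $v^2$ is the norm of the covariance matrix of the entries. In the isotropic case both tails then decay at least like $\ee^{-ct^{3/2}}$.
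\end{remark}

\begin{remark}
Let $\mathbf A$ be the adjacency matrix of a graph on $n$ vertices with independent edges of arbitrary probabilities $p_{ab}$, and let $d:=\max_a\sum_bp_{ab}(1-p_{ab})$. Corollary \ref{cor:entries} gives
\[
\E\norm{\mathbf A-\E\mathbf A}\leq2\sqrt d+Cd^{-1/6}\log^{2/3}(2n/d)\,.
\]
The additive error tends to zero as soon as $d\gg\log^4n$.
\end{remark}

\section{Summary of the operator calculus}\label{sec:calculus}

Let $\mathcal H_1$ and $\mathcal H_2$ be the spaces of square integrable functions of $(Z_i)$ with values in $\C^n$ and $\C^m$. Let $P_i$ be the projection that integrates out $Z_i$, and $Q_i:=1-P_i$. Every function has the orthogonal Hoeffding decomposition
\[
\psi=\sum_S\psi_S\,,\qquad\psi_S:=\prod_{i\in S}Q_i\prod_{i\notin S}P_i\,\psi\,.
\]
We call $\abs S$ the \emph{level} of $\psi_S$. The \emph{degree} of $\psi$ is its highest nonzero level. For an operator $A$, we write $\norm A_k$ for the norm of its restriction to functions of degree at most $k$.

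Let $(Z_i')$ be an independent copy of $(Z_i)$, and let $\psi^{(i)}$ be $\psi$ with $Z_i$ replaced by $Z_i'$. If $\psi$ has degree at most $k$ then
\begin{equation}\label{Dirichlet}
\frac12\sum_i\E\abs{\psi^{(i)}-\psi}^2=\sum_i\norm{Q_i\psi}^2=\sum_S\abs S\,\norm{\psi_S}^2\leq k\norm\psi^2\,.
\end{equation}
Since $P_iZ_iP_i=0$, multiplication by $X$ splits as
\begin{equation}\label{splitting}
X=K+L^*+N\,,\quad K:=\sum_iZ_iP_i\,,\quad L:=\sum_iZ_i^*P_i\,,\quad N:=\sum_iQ_iZ_iQ_i\,.
\end{equation}
The operators $K:\mathcal H_2\to\mathcal H_1$ and $L:\mathcal H_1\to\mathcal H_2$ raise the level by one, and $N$ preserves it. More generally, if each $W_i$ is a centred matrix-valued function of $Z_i$, we write $A_I(W):=\sum_{i\in I}W_iP_i$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[(i)] Let $A\psi=\sum_S\sum_{i\notin S}W_{i,S}\psi_S$, where $W_{i,S}$ is a centred function of $Z_i$. If $\sum_{i\notin S}\E\abs{W_{i,S}\,x}^2\leq b^2\abs x^2$ for all $S$ and $x$, then $\norm A_k\leq b\sqrt{k+1}$.
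\item[(ii)] Let $W$ be $Z$ or its adjoint, transpose or conjugate. Then for any $I$ we have $\norm{\sum_{i\in I}Q_iW_iQ_i}_k\leq v\sqrt k$.
\item[(iii)] For such $W$ and scalar $f$ of degree at most $k$, we have
\[
\E\Bigl\lVert\sum_{i\in I}P_i(W_if)\Bigr\rVert_\HS^2\leq kv^2\norm f^2\,.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The term $W_{i,S}\psi_S$ lies in the component $S\cup\{i\}$, and each component receives at most $k+1$ terms. Now use Cauchy--Schwarz.

(ii) The operator preserves each component $S$. There it is the compression of multiplication by $\sum_{i\in S\cap I}W_i$, which is bounded using \eqref{def v}.

(iii) The sum equals $\E'\sum_{i\in I}W_i'\,(Q_if)^{(i)}$, where $\E'$ integrates out $(Z_i')$. Apply Jensen's inequality, \eqref{def v} and \eqref{Dirichlet}.
\end{proof}

The next lemma says that creating one index and annihilating a different one is costly.

\begin{lemma}\label{lem:crossing}
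Let $W,\widetilde W\in\{Z,Z^*\}$ and let $I,J$ be disjoint. Let $M=(M^{aa'})$ be a matrix whose entries are operators acting only on the variables outside $I\cup J$, and define $(M^t)^{a'a}:=M^{aa'}$. For $\chi,\psi$ of degree at most $k$,
\[
\bigl\lvert\scalar{A_I(W)\chi}{MA_J(\widetilde W)\psi}\bigr\rvert\leq kv^2\norm{M^t}_k\norm\chi\norm\psi\,.
\]
\end{lemma}

\begin{proof}
Let $\alpha^{ab}$ and $\beta^{a'c}$ be the entries of $A_I(W)$ and $A_J(\widetilde W)$. Operators acting on disjoint sets of variables commute, so the scalar product equals
\[
\sum_{b,c}\sum_{a,a'}\scalar{(\beta^{a'c})^*\chi_b}{M^{aa'}(\alpha^{ab})^*\psi_c}\,.
\]
For fixed $b,c$ the inner sum is a matrix element of $M^t$ between functions of degree at most $k$. Lemma \ref{lem:basic} (iii) gives $\sum_{a,b,c}\norm{(\alpha^{ab})^*\psi_c}^2\leq kv^2\norm\psi^2$, and likewise for $\chi$. The claim follows by Cauchy--Schwarz.
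\end{proof}

We apply Lemma \ref{lem:crossing} through the standard \emph{decoupling} device. Give each index one of three colours, independently and uniformly. A sum over pairs (triples) of distinct indices is then $9$ (respectively $27$) times the average of the same sum with the indices restricted to prescribed, different colours.

\begin{lemma}\label{lem:contraction}
For $W,\widetilde W\in\{Z,Z^*\}$, any $I$ and any deterministic matrix $M$,
\[
\Bigl\lVert A_I(W)^*MA_I(\widetilde W)-\sum_{i\in I}\E[W_i^*M\widetilde W_i]\Bigr\rVert_k\leq Ckv^2\norm M\,.
\]
\end{lemma}

\begin{proof}
The diagonal terms give $\sum_{i\in I}\E[W_i^*M\widetilde W_i](1-Q_i)$. On a component of level at most $k$, at most $k$ of the $Q_i$ are nonzero, and each coefficient has norm at most $v^2\norm M$. The off-diagonal terms preserve the level, and are bounded by decoupling and Lemma \ref{lem:crossing}.
\end{proof}

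\section{Reduction to the isotropic case}\label{sec:reduction}

Every $X$ is a corner of an isotropic matrix with the same parameters.

\begin{proposition}\label{prop:padding}
Suppose that $\sigma_1^2/\sigma_2^2$ is rational. Then $X$ is the upper left corner of an isotropic sum $\widetilde X$ with the same $\sigma_1$, $\sigma_2$, $v$ and $\gamma$. If $\E XX^*=\sigma_2^2$, the upper right block of $\widetilde X$ vanishes.
\end{proposition}

\begin{proof}
See Appendix \ref{app:padding}.
\end{proof}

The dimension of $\widetilde X$ may be huge. We therefore estimate the spectral measure of individual vectors, rather than a trace. Both edges are treated at once using a sign $\zeta$. For $\zeta=+1$ we set $\kappa:=1$ and $\gamma_\zeta:=\gamma$. For $\zeta=-1$ we assume $\sigma_1\leq(1-\kappa)\sigma_2$ and set $\gamma_\zeta:=4\gamma/\kappa$. Define
\[
Y:=(XX^*)^{1/2}\,,\qquad\Delta:=\zeta(Y-\sigma_2)-\sigma_1-\gamma_\zeta\,.
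\]

\begin{proposition}\label{prop:local}
Let $X$ be isotropic. For every deterministic unit vector $e\in\C^n$ and every $s>0$,
\[
\E\scalar e{\ind{\Delta\geq s}\,e}\leq C\omega\,\ee^{-cF(s)}\,.
\]
\end{proposition}

This is proved in Section \ref{sec:outer}.

\begin{proof}[Proof of Theorems \ref{thm:upper} and \ref{thm:smin}]
Since $n\omega\geq1$, we may assume $F(s)\geq1$. Increasing $\sigma_1$ by an arbitrarily small amount, which only affects the constants, we may assume that $\sigma_1^2/\sigma_2^2$ is rational. Let $\widetilde Y:=(\widetilde X\widetilde X^*)^{1/2}$.

Put $b:=\sigma_1+\sigma_2+\gamma$ and $a:=b+s/2$. If $\norm X\geq b+s$, there is a unit vector $x\in\C^n$ with $\scalar x{\widetilde Y^2x}\geq(b+s)^2$. Hence
\[
\sum_{j\leq n}\scalar{e_j}{(\widetilde Y^2-a^2)_+e_j}\geq\scalar x{(\widetilde Y^2-a^2)_+x}\geq as\,.
\]
By Proposition \ref{prop:local}, each term on the left has expectation at most
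\[
C\omega\int_{s/2}^\infty(b+u)\,\ee^{-cF(u)}\,\mathrm du\leq C\omega\,as\,\ee^{-cF(s)}\,.
\]
Markov's inequality gives Theorem \ref{thm:upper}.

For Theorem \ref{thm:smin}, put $b:=\sigma_2-\sigma_1-4\gamma/\kappa$ and $a:=b-s/2$. We may assume $b\geq s$. Now $XX^*$ is a corner of $\widetilde Y^2$, so $s_{\min}(X)\leq b-s$ implies $\sum_{j\leq n}\scalar{e_j}{(a^2-\widetilde Y^2)_+e_j}\geq as/2$. Each term has expectation at most $C\omega a\int_{s/2}^\infty\ee^{-cF(u)}\,\mathrm du$, and we conclude as before.
\end{proof}

In Sections \ref{sec:stem}--\ref{sec:lower} the matrix $X$ is isotropic, and we normalize
\[
\sigma_1=1\,,\qquad\sigma:=\sigma_2\geq1\,,\qquad\tau:=1/\sigma\,.
\]

\section{The bare stem}\label{sec:stem}

For deterministic $e$, the vector $(KL)^le$ is the sum of $Z_{i_1}Z_{i_2}^*\cdots Z_{i_{2l}}^*e$ over all distinct indices. This is our substitute for a nonbacktracking power. By Lemma \ref{lem:contraction} and isotropy, for all $k$,
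\begin{equation}\label{almost isometry}
\norm{L^*L-\sigma^2}_k+\norm{K^*K-1}_k\leq Ckv^2\,.
\end{equation}

Let $k_0:=c_0v^{-2}$ with $c_0$ a small constant. In this section and the next we assume that $v$ is so small that $k_0\geq100$. On the levels up to $2k_0$ we define
\[
U:=L(L^*L)^{-1/2}\,,\qquad V:=K(K^*K)^{-1/2}\,,
\]
and we set $U=V=0$ on higher levels. These operators raise the level by one, and they are isometries on the levels up to $2k_0$. For $k\leq2k_0$, \eqref{almost isometry} gives
\begin{equation}\label{polar}
\norm{L-\sigma U}_k+\norm{K-V}_k\leq Ckv^2\,,
\end{equation}
and the same holds for the adjoints. Define
\[
\Lambda:=VU\,,\qquad\Pi:=1-VV^*\,,\qquad H:=\zeta\,\frac{XX^*-1-\sigma^2}\sigma\,.
\]
The operator $\Pi$ is a projection with $\Pi\Lambda=0$, and $\Pi e=e$ for deterministic $e$. The edge $Y=\sigma+\zeta$ corresponds to $H=2$.

\begin{lemma}\label{lem:stem}
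Let $1\leq k\leq k_0$, and set
\[
D:=1-\zeta\Lambda\,,\qquad\Gamma:=1+\zeta\tau\Pi\,,\qquad B:=N(U+\tau V^*)+(U^*+\tau V)N^*\,.
\]
For $\chi,\psi\in\mathcal H_1$ of degree at most $k$,
\[
\scalar\chi{(2-H)\psi}=\scalar{D\chi}{\Gamma D\psi}-\zeta\scalar\chi{B\psi}+O\bigl(kv^2\norm\chi\norm\psi\bigr)\,.
\]
Moreover, $\kappa\leq\Gamma\leq2$ and $\abs{\scalar\psi{H\psi}}\leq4\norm\psi^2$.
\end{lemma}

\begin{proof}
By \eqref{splitting} and \eqref{polar} we have $X^*\psi=\sigma U\psi+V^*\psi+N^*\psi+O(kv^2\norm\psi)$, and $\norm N_k\leq v\sqrt k$. Multiplying out $\scalar{X^*\chi}{X^*\psi}$ yields
\begin{equation}\label{H expansion}
\zeta H=\Lambda+\Lambda^*-\tau\Pi+B+O(kv^2)
\end{equation}
as a form on functions of degree at most $k$. On these functions $D^*D=2-\zeta(\Lambda+\Lambda^*)$ and $D^*\Pi D=\Pi$, which gives the identity. The last claim follows from \eqref{H expansion} if $c_0$ is small.
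\end{proof}

The vectors $\Lambda^le$ are orthonormal, and $\Lambda+\Lambda^*-\tau\Pi$ maps $\Lambda^le$ to $\Lambda^{l+1}e+\Lambda^{l-1}e$ for $l\geq1$. Thus \eqref{H expansion} is the Chebyshev recursion, perturbed by the boughs $B$.

\section{The boughs}\label{sec:boughs}

\subsection{Sketch of the argument}

On functions of degree $k$, the operator $B$ has norm up to $v\sqrt k$, while we can only afford the square $kv^2$. However, a vector near the edge has small energy $\norm{D\psi}$, so it is close to $\Lambda^2\psi$. It is therefore enough to estimate $B$ after two fresh steps have been added on both sides. These steps average the fluctuating part of a bough, and only the deterministic matrix $\E[X\Theta X]$ survives.

\subsection{Sum over coinciding indices}

\begin{proposition}\label{prop:boughs}
For $1\leq k\leq k_0+4$ we have
\[
\bigl\lVert L^*K^*NLK-\E[X\Theta X]\bigr\rVert_k\leq Ckv^2\sigma^2\,.
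\]
\end{proposition}

\begin{proof}
We use throughout that $v\sqrt k\leq1$, and that $L$ and $K$ have norms at most $C\sigma$ and $C$ on the relevant levels. Split
\[
K^*NL=\sum_{j,i,l}P_jZ_j^*\,Q_iZ_iQ_i\,Z_l^*P_l=T_1+T_2+T_3+T_4
\]
according to the cases $j=i=l$; $j\neq i=l$; $j=i\neq l$; and $j,l\neq i$.

\emph{The term $T_1$.} We have $T_1=\Theta-\sum_i\E[Z_i^*Z_iZ_i^*]Q_i$. The sum has norm at most $(k+1)v^3$ on degree $k+1$. Lemma \ref{lem:contraction} with $M=\Theta$ and $\norm\Theta\leq v\sigma$ then gives
\[
\bigl\lVert L^*T_1K-\E[X\Theta X]\bigr\rVert_k\leq Ckv^3\sigma\,.
\]

\emph{The term $T_2$.} Let $\Phi_i:=Z_iZ_i^*-\E Z_iZ_i^*$. Since $P_iZ_iP_i=0$,
\begin{equation}\label{T2K}
T_2K=\sum_i\sum_{j,l\neq i}P_jZ_j^*\,\Phi_iP_i\,Z_lP_l\,.
\end{equation}
For the part $j\neq l$ we decouple and use Lemma \ref{lem:crossing} with $M=A_I(\Phi)$. As $\Phi_i$ is Hermitian and $\sum_i\E\Phi_i^2\leq\sum_i\E(Z_iZ_i^*)^2\leq v^2\sigma^2$, Lemma \ref{lem:basic} (i) gives $\norm{M^t}_{k+1}\leq Cv\sigma\sqrt k\leq C\sigma$. So this part is bounded by $Ckv^2\sigma$.

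The part $j=l$ has the form of Lemma \ref{lem:basic} (i), where $W_{i,S}$ is the centred version of
\[
G_{i,S}:=\sum_{j\notin S\cup\{i\}}\E'\bigl[(Z_j')^*Z_iZ_i^*Z_j'\bigr]\,.
\]
For a unit vector $y$, \eqref{v consequences} gives $\sum_j\abs{Z_i^*Z_j'y}^2\leq v^4$. By Cauchy--Schwarz, $\abs{G_{i,S}\,x}^2\leq v^4\sum_j\E'\abs{Z_i^*Z_j'x}^2$. Hence
\[
\sum_{i\notin S}\E\abs{W_{i,S}\,x}^2\leq v^4\sum_{i,j}\E\abs{Z_i^*Z_j'x}^2=v^4\sigma^2\abs x^2\,,
\]
and this part is bounded by $v^2\sigma\sqrt{k+1}$. Altogether $\norm{T_2K}_k\leq Ckv^2\sigma$, so that $\norm{L^*T_2K}_k\leq Ckv^2\sigma^2$.

\emph{The term $T_3$.} The operator $T_3^*L$ is \eqref{T2K} with $Z$ and $Z^*$ exchanged. The preceding bounds used only that both variances are at most $\sigma^2$ and that their product is $\sigma^2$. Hence $\norm{T_3^*L}_k\leq Ckv^2\sigma$, and $\norm{L^*T_3K}_k\leq Ckv^2\sigma$.

\emph{The term $T_4$.} For $j\neq l$ we decouple and use Lemma \ref{lem:crossing} with $M=\sum_{i\in I}Q_iZ_iQ_i$. By Lemma \ref{lem:basic} (ii), the result is at most $Ckv^2\cdot v\sqrt k$. The part $j=l$ preserves each component $S$. There it is the compression of multiplication by
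\[
\sum_{j\notin S}\E'\bigl[(Z_j')^*M_S(Z_j')^*\bigr]\,,\qquad M_S:=\sum_{i\in S}Z_i\,.
\]
By Cauchy--Schwarz, $\E X^*X=1$ and \eqref{v consequences}, this matrix has norm at most $v\norm{M_S}_\HS\leq v^2\abs S^{1/2}$. Thus $\norm{T_4}_{k+1}\leq Ckv^2$ and $\norm{L^*T_4K}_k\leq Ckv^2\sigma$.
\end{proof}

\subsection{Conclusion of the estimate}

Set $g:=2(1+\tau)\gamma$, so that $g\leq4\gamma\leq4v$.

\begin{proposition}\label{prop:key}
Let $1\leq k\leq k_0$ and $\epsilon:=v\sqrt k$. For $\chi,\psi\in\mathcal H_1$ of degree at most $k$,
\begin{multline}\label{key}
\bigl\lvert\scalar\chi{(2-H)\psi}-\scalar{D\chi}{\Gamma D\psi}\bigr\rvert
\leq(g+C\epsilon^2)\norm\chi\norm\psi+C\epsilon\norm{D\chi}\norm\psi\\
+C\norm\chi\bigl(\epsilon\norm{D\psi-\E\psi}+v\abs{\E\psi}\bigr)\,.
\end{multline}
In particular,
\begin{equation}\label{energy}
\frac\kappa2\norm{D\psi}^2-(g+Ckv^2)\norm\psi^2\leq\scalar\psi{(2-H)\psi}\leq3\norm{D\psi}^2+(g+Ckv^2)\norm\psi^2\,.
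\end{equation}
\end{proposition}

\begin{proof}
By Proposition \ref{prop:boughs} and \eqref{polar}, the operator $G:=U^*V^*NUV$ satisfies $\norm G_{k+4}\leq\gamma+C\epsilon^2$. On the relevant levels,
\[
\Lambda^{*2}N(U+\tau V^*)\Lambda^2=\Lambda^*GU(\Lambda+\tau)\,.
\]
Hence $\abs{\scalar{\Lambda^2\chi}{B\Lambda^2\psi}}\leq(g+C\epsilon^2)\norm\chi\norm\psi$. Next, $1-\Lambda^2=(1+\zeta\Lambda)D$, so that
\[
\scalar\chi{B\psi}-\scalar{\Lambda^2\chi}{B\Lambda^2\psi}
=\scalar{(1+\zeta\Lambda)D\chi}{B\psi}+\scalar{\Lambda^2\chi}{B(1+\zeta\Lambda)D\psi}\,.
\]
In the last term we write $D\psi=(D\psi-\E\psi)+\E\psi$. Since $\norm B_{k+4}\leq C\epsilon$ and $\norm B_2\leq Cv$, Lemma \ref{lem:stem} yields \eqref{key}.

Finally, $\E\psi$ is the level zero component of $D\psi$. So the last line of \eqref{key} is at most $C\epsilon\norm\chi\norm{D\psi}$, and \eqref{energy} follows from Young's inequality.
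\end{proof}

\section{Proof of Proposition \ref{prop:local}}\label{sec:outer}

Let $H_k$ be the compression of $H$ to functions of degree at most $k$. For small $v$ and $k\leq k_0$, Lemma \ref{lem:stem} and \eqref{energy} give
\begin{equation}\label{compressed}
-4\leq H_k\leq2+g+Ckv^2\,.
\end{equation}
Multiplication by $H$ raises the degree by at most two. Hence, for a polynomial $q$,
\begin{equation}\label{finite speed}
q(H)\varphi=q(H_k)\varphi\qquad\text{if}\quad\deg\varphi+2\deg q\leq k\,.
\end{equation}

\subsection{Functions of low degree}

\begin{lemma}\label{lem:tail}
Let $v$ be arbitrary, let $s>0$, and let $\varphi\in\mathcal H_1$ have degree at most $c\min\{s,1\}v^{-2}$. Then
\[
\norm{\ind{\Delta\geq s}\varphi}\leq C\ee^{-cF(s)}\norm\varphi\,.
\]
If $s\geq12$, the same holds with $\abs{Y-\sigma}$ in place of $\Delta$.
\end{lemma}

\begin{proof}
First let $s\geq12$. Since $\Delta\leq\abs{Y-\sigma}$, it suffices to prove the second claim. Take $k:=\lfloor cs^2v^{-2}\rfloor$. By \eqref{splitting}, \eqref{almost isometry} and Lemma \ref{lem:basic} (ii), every unit vector $\psi$ of degree at most $3k$ satisfies
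\[
\bigl\lvert\norm{X^*\psi}-\sigma\bigr\rvert\leq1+Cv\sqrt k\leq s/6\,.
\]
So the compression of $Y^2-\sigma^2$ to degree $3k$ has norm at most $s\max\{\sigma,s\}/2$. On the other hand, $\abs{Y-\sigma}\geq s$ implies $\abs{Y^2-\sigma^2}\geq s\max\{\sigma,s\}$. Applying $(Y^2-\sigma^2)^k$ to $\varphi$ as in \eqref{finite speed}, we get $\norm{\ind{\abs{Y-\sigma}\geq s}\varphi}\leq2^{-k}\norm\varphi$.

Now let $s<12$. We may assume that $F(s)$ is large, so that $v$ is small and $sv^{-2}$ is large. We claim that
\begin{equation}\label{Delta to H}
H\geq2+g+\kappa s\qquad\text{on the spectral subspace }\Delta\geq s\,.
\end{equation}
For $\zeta=1$ this follows by squaring $Y\geq\sigma+1+\gamma+s$. For $\zeta=-1$ it follows from $Y^2\leq(\sigma-1)(\sigma-1-\gamma_\zeta-s)$ and $1-\tau\geq\kappa$.

Take $k:=\lfloor c\min\{s,1\}v^{-2}\rfloor$. By \eqref{compressed}, the spectrum of $H_{3k}$ lies in $[-4,2+g+\kappa s/2]$. Let $q$ be the $k$-th Chebyshev polynomial of the first kind, rescaled to this interval. Then $\norm{q(H)\varphi}\leq\norm\varphi$ by \eqref{finite speed}, while $q\geq\frac12\ee^{ck\sqrt s}$ on $[2+g+\kappa s,\infty)$. As $k\sqrt s\geq cF(s)$, the claim follows from \eqref{Delta to H}.
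\end{proof}

\subsection{The mass near the edge}

Lemma \ref{lem:tail} with $\varphi=e$ is Proposition \ref{prop:local} without the factor $\omega$. To gain this factor we may assume that $v$ is small, since otherwise $\omega\geq c$. Set
\[
\eta_0:=v^{4/3}+\gamma\,,\qquad j:=\lceil\eta_0^{-1/2}\rceil\,,\qquad k:=4j\,.
\]
Then $\eta_0^{3/2}\leq C\omega$ and $kv^2\leq Cv^{4/3}$. Let $\mu$ be the spectral measure of $H_k$ in the vector $e$. By \eqref{compressed} it is supported in $[-4,2+C\eta_0]$.

\begin{lemma}\label{lem:mass}
For all $\eta\geq\eta_0$ we have $\mu([2-\eta,\infty))\leq C\eta^{3/2}$.
\end{lemma}

\begin{proof}
It suffices to consider $C_1\eta_0\leq\eta\leq1$ for a large constant $C_1$. Put $G:=2+\eta-H_k$ and $\norm\chi_*^2:=\norm{D\chi}^2+\eta\norm\chi^2$. By \eqref{energy}, $\scalar\chi{G\chi}\geq c\norm\chi_*^2$.

We approximate $G^{-1}e$ by a sum of stems. With $\ell:=\lceil\eta^{-1/2}\rceil\leq j$, let
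\[
\psi:=\sum_{l=0}^{\ell-1}\Bigl(1-\frac l\ell\Bigr)(\zeta\Lambda)^le\,,\qquad\text{so that}\qquad D\psi=e-\frac1\ell\sum_{l=1}^\ell(\zeta\Lambda)^le\,.
\]
Thus $\E\psi=e$, $\norm\psi\leq C\eta^{-1/4}$ and $\norm{D\psi-e}\leq\eta^{1/4}$. Moreover, $\scalar{D\chi}{\Gamma e}=(1+\zeta\tau)\scalar\chi e$. Since $g+\epsilon^2\leq C\eta$ and $v\leq\eta^{3/4}$, \eqref{key} gives
\[
\bigl\lvert\scalar\chi{G\psi}-(1+\zeta\tau)\scalar\chi e\bigr\rvert\leq C\eta^{1/4}\norm\chi_*
\]
for all $\chi$ of degree at most $k$. Choosing $\chi=\psi-(1+\zeta\tau)G^{-1}e$ we find $\norm\chi_*\leq C\eta^{1/4}$, and hence $\norm\chi\leq C\eta^{-1/4}$. As $1+\zeta\tau\geq\kappa$, we get $\norm{G^{-1}e}\leq C\eta^{-1/4}$. Finally, $\mu([2-\eta,\infty))\leq(2\eta)^2\norm{G^{-1}e}^2$.
\end{proof}

\subsection{Conclusion of the proof}

Define a polynomial $q$ of degree $2j$ by
\[
q(3\cos\theta-1):=\biggl(\frac{\sin((2j+1)\theta/2)}{(2j+1)\sin(\theta/2)}\biggr)^2\,.
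\]
It satisfies $\abs{q(x)}\leq\min\{1,C\eta_0/(2-x)\}$ on $[-4,2]$. Moreover $q\geq1$ on $[2,\infty)$, and $q\leq C$ on $[2,2+C\eta_0]$. By \eqref{finite speed}, Lemma \ref{lem:mass} and a dyadic decomposition,
\[
\norm{q(H)e}^2=\int q^2\,\mathrm d\mu\leq C\sum_{r\geq0}4^{-r}(2^r\eta_0)^{3/2}\leq C\omega\,.
\]
By \eqref{Delta to H}, which holds for all $s>0$, we have $\norm{\ind{\Delta\geq s}e}\leq\norm{\ind{\Delta\geq s}q(H)e}$. If $k\leq c\min\{s,1\}v^{-2}$, we apply Lemma \ref{lem:tail} to $\varphi=q(H)e$. Otherwise $s\leq Ckv^2\leq Cv^{4/3}$, so that $F(s)\leq C$ and no exponential factor is needed. This proves Proposition \ref{prop:local}. \qed

\section{Proof of Theorem \ref{thm:lower}}\label{sec:lower}

\subsection{Sketch of the argument}

In this section $\zeta=1$ and $\lambda:=\norm X$. Suppose that a scalar function $f$ of low degree were concentrated on the event $\lambda\leq\sigma+1-s$. Attaching to $f$ a slowly varying combination of stems gives a vector whose spectral measure sits at the edge. Since stems almost commute with functions of $\lambda$, this vector still lives on the same event, which is a contradiction. So every function supported on the event has high degree. But a Lipschitz function of $\lambda$ has small Dirichlet form, and hence the event is unlikely.

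\subsection{A commutator bound}

Let $x,y$ be unit vectors with $\lambda=\scalar x{Xy}$. Then $\lambda-\lambda^{(i)}\leq\abs{\scalar x{(Z_i-Z_i')y}}$. This gives the familiar one-sided estimate (cf.\ \cite[Chapter 3]{BLM})
\begin{equation}\label{one sided}
\sum_i(\lambda-\lambda^{(i)})_+^2\leq4v^2\,.
\end{equation}
Define the seminorm
\[
\rho(\psi)^2:=\sum_i\E\abs{W_i(\psi^{(i)}-\psi)}^2\,,
\]
where $W=Z^*$ on $\mathcal H_1$ and $W=Z$ on $\mathcal H_2$.

\begin{lemma}\label{lem:commutator}
Let $v$ be small, $1\leq k\leq k_0$, and let $\chi,\psi$ have degree at most $k$ and norm at most one.
\begin{enumerate}
\item[(i)] If $h$ is an $r$-Lipschitz function of $\lambda$ with values in $[0,1]$, then
\[
\bigl\lvert\scalar\chi{hV\psi}-\scalar{V^*\chi}{h\psi}\bigr\rvert\leq Crv\bigl(v+\rho(\chi)+\rho(\psi)\bigr)+Ckv^2\,.
\]
\item[(ii)] We have $\rho(\psi)\leq v\sqrt{2k}$ and $\rho(V\psi)\leq C(v+kv^2)$.
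\end{enumerate}
Both statements also hold for $U$ in place of $V$.
\end{lemma}

\begin{proof}
(i) By \eqref{polar} we may replace $V$ with $K$. We have
\[
\scalar{K^*\chi}{h\psi}-\scalar\chi{hK\psi}=\sum_i\E\bigl[(h^{(i)}-h)\scalar\chi{Z_i\psi^{(i)}}\bigr]\,,
\]
where scalar products inside an expectation are taken pointwise. Let $d_i:=(h^{(i)}-h)\ind{\lambda^{(i)}<\lambda}$, so that $\abs d\leq2rv$ by \eqref{one sided}. On the event $\lambda^{(i)}>\lambda$ we exchange $Z_i$ and $Z_i'$. The sum becomes
\[
\E\sum_id_i\Bigl[\scalar\chi{(Z_i-Z_i')\psi}+\scalar\chi{Z_i(\psi^{(i)}-\psi)}-\scalar{(Z_i')^*(\chi^{(i)}-\chi)}\psi\Bigr]\,.
\]
The first term is at most $4rv^2$ by \eqref{def v}. By Cauchy--Schwarz, the other two are at most $2rv\rho(\psi)$ and $2rv\rho(\chi)$.

(ii) The first bound follows from \eqref{Dirichlet}. Together with \eqref{polar}, it reduces the second to a bound on $\rho(K\psi)$. With $K_i:=\sum_{j\neq i}Z_jP_j$,
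\[
(K\psi)^{(i)}-K\psi=(Z_i'-Z_i)P_i\psi+K_i(\psi^{(i)}-\psi)\,.
\]
For the first term,
\[
\sum_i\E\abs{Z_i^*(Z_i'-Z_i)P_i\psi}^2\leq2v^2\sum_i\scalar\psi{\E[Z_i^*Z_i]P_i\psi}\leq2v^2\,.
\]
For the second term, condition on $Z_i=z$ and on $Z_i'$. Lemma \ref{lem:contraction} and \eqref{v consequences} give $\norm{K_i^*zz^*K_i}_k\leq Ckv^4$. By \eqref{Dirichlet}, the sum over $i$ is then at most $Ck^2v^4$.

For $U$ we argue in the same way with $L/\sigma$ in place of $K$.
\end{proof}

\subsection{Functions of low degree reach the edge}

\begin{proposition}\label{prop:reach}
There are constants $c_1,s_0,C_0>0$ with the following property. Let $C_0(v^{4/3}+\gamma)\leq s\leq s_0$. Then every scalar $f$ of degree at most $k:=\lfloor c_1sv^{-2}\rfloor$ satisfies
\[
\E\abs f^2\ind{\lambda\leq\sigma+1-s}\leq\tfrac12\norm f^2\,.
\]
\end{proposition}

\begin{proof}
Let $\norm f=1$ and $\ell:=\lceil as^{-1/2}\rceil$. We first choose $a\geq2$ large and $c_1$ small, and then $s_0$ small and $C_0$ large; the constants $C$ below do not depend on these choices. In particular we may assume that $v$ is small, $2\ell\leq k$ and $3k\leq k_0$. Let $h$ be the piecewise linear function of $\lambda$ that equals $1$ for $\lambda\leq\sigma+1-s$ and $0$ for $\lambda\geq\sigma+1-s/2$.

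Fix a unit vector $e\in\C^n$ and put $\varphi:=\Pi(fe)$. Lemma \ref{lem:basic} (iii) gives $\norm{K^*(fe)}\leq v\sqrt k$. Hence, by \eqref{polar},
\begin{equation}\label{phi close}
\norm{\varphi-fe}=\norm{V^*(fe)}\leq C\sqrt s\,.
\end{equation}
Since $V^*\varphi=0$, the vectors $\Lambda^l\varphi$, $0\leq l\leq\ell$, are orthogonal and have norm $\norm\varphi\leq1$. Let $b_l:=(2/\ell)^{1/2}\sin(\pi l/\ell)$, so that $\sum_{l=0}^\ell b_l^2=1$. Define
\[
\Psi_\ell:=0\,,\qquad\Psi_l:=b_l\varphi+\Lambda\Psi_{l+1}\quad(0\leq l<\ell)\,.
\]
These vectors have degree at most $2k$ and norm at most one. Moreover, $\norm{D\Psi_0}\leq C/\ell$.

We first show that $\Psi_0$ gives little weight to $h$. By \eqref{energy},
\[
\scalar{\Psi_0}{(2-H)\Psi_0}\leq C(\ell^{-2}+\gamma+kv^2)\,.
\]
We have $H-2\leq4(\gamma+\Delta_+)+(\gamma+\Delta_+)^2$, and Lemma \ref{lem:tail} applies to $\Psi_0$ at all thresholds above $Ckv^2$. Integrating it gives
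\[
\scalar{\Psi_0}{(H-2)_+\Psi_0}\leq C(\gamma+kv^2+v^{4/3})\,.
\]
Adding the two bounds controls $\scalar{\Psi_0}{(2-H)_+\Psi_0}$. Wherever $h\neq0$ we have $2-H\geq s/2$. Therefore
\begin{equation}\label{at the edge}
\scalar{\Psi_0}{h\Psi_0}\leq C(a^{-2}+c_1+C_0^{-1})\leq\tfrac18\,.
\end{equation}

Next, we remove the stem one step at a time. We have
\[
\scalar{\Psi_l}{h\Psi_l}=b_l^2\scalar\varphi{h\varphi}+2\operatorname{Re}\scalar{b_l\varphi}{hVU\Psi_{l+1}}+\scalar{VU\Psi_{l+1}}{hVU\Psi_{l+1}}\,.
\]
Note that $b_l\leq Cs^{1/4}$, $v\leq s^{3/4}$ and $kv^2\leq s$. By Lemma \ref{lem:commutator} (ii), the seminorm $\rho$ is at most $Cs^{3/4}$ on each of $b_l\varphi$, $U\Psi_{l+1}$, $VU\Psi_{l+1}$ and $\Psi_{l+1}$. We apply Lemma \ref{lem:commutator} (i) with $r=2/s$, once to the second term, where $V^*\varphi=0$, and twice to the third. This gives
\[
\scalar{\Psi_l}{h\Psi_l}=b_l^2\scalar\varphi{h\varphi}+\scalar{\Psi_{l+1}}{h\Psi_{l+1}}+O(vs^{-1/4}+s)\,.
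\]
Summing over $l$, we find
\[
\bigl\lvert\scalar{\Psi_0}{h\Psi_0}-\scalar\varphi{h\varphi}\bigr\rvert\leq Ca\bigl(vs^{-3/4}+\sqrt s\bigr)\leq Ca\bigl(C_0^{-3/4}+\sqrt{s_0}\bigr)\leq\tfrac18\,.
\]
With \eqref{phi close} and \eqref{at the edge} we conclude that $\E\abs f^2h\leq\frac14+C\sqrt{s_0}\leq\frac12$.
\end{proof}

\subsection{Conclusion of the proof}

Let $s$ and $k$ be as in Proposition \ref{prop:reach}, and write $p(u):=\P(\lambda\leq\sigma+1-u)$. For $u\geq s$ and $w>0$ consider
\[
f:=\min\bigl\{1,(\sigma+1-u-\lambda)_+/w\bigr\}\,.
\]
Let $f_0$ be its projection onto degree at most $k$. Since $f$ vanishes unless $\lambda\leq\sigma+1-s$, Proposition \ref{prop:reach} gives $\norm{f_0}^2=\scalar f{f_0}\leq\norm f\norm{f_0}/\sqrt2$. So at least half of $\norm f^2$ lies above level $k$, and
\[
\sum_i\norm{Q_if}^2\geq\frac{c_1s}{2v^2}\,p(u+w)\,.
\]
On the other hand, by symmetry, \eqref{one sided} and $\abs{\lambda-\lambda^{(i)}}\leq2R$,
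\[
\sum_i\norm{Q_if}^2=\E\sum_i(f^{(i)}-f)^2\,\ind{\lambda^{(i)}<\lambda}\leq\frac{4v^2}{w^2}\,p(u-2R)\,.
\]
Thus
\begin{equation}\label{recursion}
p(u+w)\leq\frac{Cv^4}{sw^2}\,p(u-2R)\,.
\end{equation}
Taking $u=w=s$ gives $p(2s)\leq Cv^4s^{-3}$. Taking for $w$ a large multiple of $v^2s^{-1/2}$ gives $p(u+2R+w)\leq p(u)/2$ for $u\geq s$. Iterating from $u=2s$, we obtain
\begin{equation}\label{lower final}
p(3s)\leq\frac{Cv^4}{s^3}\exp\Bigl(-c\min\Bigl\{\frac{s^{3/2}}{v^2},\frac sR\Bigr\}\Bigr)\,.
\end{equation}

Now let $t$ be as in Theorem \ref{thm:lower}, and recall that $\delta=v^{4/3}$. We may assume that $t$ exceeds a large constant. If $t\delta\leq13$, then $v$ and $\gamma\leq v$ are small. We may therefore apply \eqref{lower final} with $s:=\min\{C_0\gamma+t\delta/3,s_0\}\geq ct\delta$, which gives the claim.

If $t\delta>13$, then on the event $\lambda\leq\sigma+1-t\delta$ the whole spectrum of $Y$ satisfies $\abs{Y-\sigma}\geq t\delta-1$. Lemma \ref{lem:tail} with $\varphi=e$ bounds the probability by $C\ee^{-cF(t\delta)}\leq Ct^{-3}\ee^{-ct^{3/2}}$. \qed

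\section{Proof of Corollary \ref{cor:entries}}\label{sec:entries}

For independent entries take the summands $X_{ab}e_ae_b^*$. They are orthogonal for the Hilbert--Schmidt product, so $v=\sigma_*$ is admissible. In the Hermitian case group the entries $(a,b)$ and $(b,a)$ together, and take $v=\sqrt2\,\sigma_*$. In both cases \eqref{def sigma} holds with the parameters \eqref{entry parameters}, and all entries of $\Theta$ are bounded by $\sigma_*^3$.

In the first case $\E[X\Theta X]_{ab}=\Theta_{ba}\,\E X_{ab}^2$. In the Hermitian case the same formula holds off the diagonal, and $\E[X\Theta X]_{aa}=\sum_b\Theta_{bb}\,\E\abs{X_{ab}}^2$. Schur's test gives $\norm{\E[X\Theta X]}\leq2\sigma_*^3\sigma_1\sigma_2$. Together with $\gamma\leq v$, this yields
\[
\gamma\leq C\min\{\sigma_*,\sigma_*^3/\sigma_1^2\}\leq C\delta_*\,,\qquad\omega\leq C\sigma_*^2/\sigma_1^2\,.
\]
All three claims are trivial for bounded $t$, since $n\sigma_*^2\geq\sigma_1^2$. For large $t$ we may absorb $C\gamma$ into $t\delta_*/2$. Now (i) follows from Theorem \ref{thm:upper}, and (ii) from Theorem \ref{thm:lower}.

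In (iii) the Hermitian case cannot occur. Multiply each row of $X$ by a factor at most one, so that all row sums of the variances become $\sigma_0^2$. This does not increase $s_{\min}(X)$, the entries, or the column sums. Then apply Theorem \ref{thm:smin} with $\sigma_2=\sigma_0$. \qed

\appendix

\section{Proof of Proposition \ref{prop:padding}}\label{app:padding}

Let $E_1:=\sigma_1^2-\E X^*X$ and $E_2:=\sigma_2^2-\E XX^*$; both are nonnegative. Choose large integers $n',m'$ with $(n+n')\sigma_2^2=(m+m')\sigma_1^2$. Since $\tr\E X^*X=\tr\E XX^*$, we can define $w>0$ by
\[
w^2n'm'=n'\sigma_2^2-\tr E_1=m'\sigma_1^2-\tr E_2\,.
\]
Let $\Xi,\Xi',\Xi''$ be matrices of independent symmetric signs, independent of $X$, of sizes $n\times m'$, $n'\times m$ and $n'\times m'$. Set
\[
\widetilde X:=\begin{pmatrix}X&E_2^{1/2}\,\Xi/\sqrt{m'}\\ \Xi'E_1^{1/2}/\sqrt{n'}&w\,\Xi''\end{pmatrix}\,,
\]
with one new summand for each sign. Then $\E\widetilde X\widetilde X^*$ is block diagonal, with blocks $\E XX^*+E_2$ and $\tr E_1/n'+w^2m'$. Both equal $\sigma_2^2$. Similarly $\E\widetilde X^*\widetilde X=\sigma_1^2$.

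The four blocks are orthogonal for the Hilbert--Schmidt product. The three new ones satisfy \eqref{def v} with constants $\sigma_2/\sqrt{m'}$, $\sigma_1/\sqrt{n'}$ and $w$, which are less than $v$ if $n',m'$ are large. Hence $\widetilde X$ satisfies \eqref{def v} with the same $v$.

The new summands have symmetric laws, so $\widetilde\Theta$ is $\Theta$ extended by zeros. Each new summand $Z$ is supported in new rows or in new columns, so that $Z\widetilde\Theta Z=0$. Therefore $\gamma$ is unchanged. Finally, if $E_2=0$ then the upper right block vanishes. \qed

\section{List of concepts and symbols}\label{app:list}

\begin{tabular}{ll}
$\sigma_1,\sigma_2,v,R$ & Variance and size parameters; Section \ref{sec:setup}.\\
$\Theta,\gamma$ & Third moment and the resulting correction; \eqref{def gamma}.\\
$\delta,\omega,F$ & Tracy--Widom scale, prefactor, rate; Section \ref{sec:setup}.\\
level, degree, $\norm\cdot_k$ & Hoeffding grading; Section \ref{sec:calculus}.\\
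$K,L,N$ & Raising and neutral parts of $X$ and $X^*$; \eqref{splitting}.\\
$\zeta,Y,\Delta$ & Choice of edge, $(XX^*)^{1/2}$, excess; Section \ref{sec:reduction}.\\
$U,V,\Lambda,\Pi,H$ & Stem operators and rescaled matrix; Section \ref{sec:stem}.\\
$D,\Gamma,B$ & Energy form and boughs; Lemma \ref{lem:stem}.
\end{tabular}

\end{document}
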